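# THE GENERA OF CURVES ON A GENERIC HYPERSURFACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve asymptotically the problem of which integers are geometric genera of curves on a very general hypersurface of degree $d$ in $\mathbb P^n$. For every $n\ge3$ the largest missing genus is $\frac12d^{5/2}+O(d^{9/4})$, and the number of missing genera is $\frac13d^{5/2}+O(d^{9/4})$. For surfaces we also locate the genera degree by degree, and obtain the asymptotically sharp form of the Clemens–Xu genus bound for curves of degree up to about $d^2/36$.

&nbsp;

Let $X\subset\mathbb P^n$ be a very general complex hypersurface of degree $d$. A *gap* of $X$ is a nonnegative integer that is not the geometric genus of an integral curve on $X$. By a theorem of J. A. Chen [ChJ] there are finitely many gaps.

For $n=3$ and $d\ge5$, work of Clemens [C] and Xu [X] (see also [CL]) shows that a curve of degree $e$ and geometric genus $g$ satisfies $2g-2>(d-5)e$. Coskun and Riedl [CR] raised the coefficient to $d-5+1/d$. Xu also found the first interval of gaps, $[0,\frac12d(d-3)-3]$.

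Ciliberto, Flamini and Zaidenberg [CFZ1] posed the problem of determining all the gaps, and found the second interval, $[\frac12(d^2-3d+4),\,d^2-2d-9]$, for $d\geq 6$. They also obtained intervals of non-gaps by imposing up to $\dim|\mathcal O_X(k)|$ nodes on curves in $|\mathcal O_X(k)|$. These intervals overlap once $k$ has order $d^{2/3}$, which bounds the last gap by $O(d^{8/3})$; see [CFZ1], [CFZ2].

Here we find the asymptotic size of the last gap and of the set of gaps. The answer turns out not to depend on $n$.

We call $X$ *generic* if it has an equation whose coefficients are algebraically independent over $\mathbb Q$. Any two such hypersurfaces are conjugate under $\operatorname{Aut}(\mathbb C)$, so for our purposes generic and very general are interchangeable. *Genus* always means geometric genus.

**Theorem 1.** *Fix $n\ge3$. Let $L(n,d)$ be the largest gap, and $N(n,d)$ the number of gaps, of a generic hypersurface of degree $d$ in $\mathbb P^n$. Then, as $d\to\infty$,*
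$$L(n,d)=\tfrac12d^{5/2}+O(d^{9/4}),\qquad N(n,d)=\tfrac13d^{5/2}+O(d^{9/4}).$$
*For $n=3$ the first error term has the correct order: for large $d$,*
$$\tfrac1{61}\,d^{9/4}\le L(3,d)-\tfrac12d^{5/2}\le35\,d^{9/4}.$$

For surfaces there is a finer statement. The *sectional genus* of an integral surface is the genus of its general plane section. Put
$$\gamma(k,\pi)=k\binom d2+d(\pi-1)+1 .$$
This is the genus of a general section of degree $d$ of a surface of degree $k$ and sectional genus $\pi$.

**Theorem 2.** *Let $X\subset\mathbb P^3$ be generic of degree $d\ge5$.*

*(i) The genus of every integral curve in $|\mathcal O_X(k)|$ has the form $\gamma(k,\pi)-\nu$, where*
$$0\le\pi\le\binom{k-1}2,\qquad 0\le\nu\le162\,\frac{(k+\pi)^2}{k}.$$

*(ii) If $k\le d$, then $\gamma(k,\pi)-\nu$ is the genus of such a curve for all integers $\pi,\nu$ with*
$$0\le\pi\le\binom{k-1}2,\qquad 0\le\nu\le2^{-10}\,\frac{(k+\pi)^2}{k}.$$

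**Corollary 3.** *If $1\le k\le d/36-6$, the least genus $g$ of a curve of degree $e=kd$ on a generic surface of degree $d$ in $\mathbb P^3$ satisfies*
$$\Big(d-1-\frac{324}d\Big)e-2d\ \le\ 2g-2\ \le\ (d-1)e-2d .$$

*Remarks.* 1. For fixed $k$ and large $d$, Theorem 2 says that the genera in degree $kd$ form exactly $\binom{k-1}2+1$ clusters, spaced $d$ apart, whose lengths are bounded independently of $d$.

2. We do not determine the exact endpoints of these clusters, and we have not optimized the constants.

Part (i) of Theorem 2 bounds the total tangency between $X$ and an arbitrarily singular surface $S$, and is proved in Section 1. We deform $S$ together with $X$ in directions given by products of linear forms, varying one factor at a time. This technique comes from [X], [CLR] and [R]. Here it yields a nef divisor on a resolution of $S$, to which we apply the Hodge index theorem. Part (ii) is proved in Section 2, by carrying the construction of nodal curves in [CC] and [CFZ1] over to families of non-normal surfaces. Section 3 counts the gaps. The extra ingredient needed for $n>3$ is in the Appendix.

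We use the Noether–Lefschetz theorem, by which every curve on a generic surface of degree at least 4 in $\mathbb P^3$ is cut out by another surface. We also use the following three inequalities.

* An integral curve of degree $e$ and genus $g$ on a generic $X\subset\mathbb P^n$ satisfies ([C], and [V] for arbitrary singularities)
$$2g-2\ge(d-2n+1)e.\tag1$$

* Let $X\subset\mathbb P^3$ be generic, and let $\beta:B\to\mathbb P^3$ be a nonconstant map from a smooth connected projective curve with $\beta(B)\not\subset X$. Then
$$2g(B)-2+\#\beta^{-1}(X)\ge(d-6)\deg\beta^*\mathcal O(1).\tag2$$
For $\beta$ birational onto its image this is [ChX, Theorem 1.7]; see also [PR]. The general case follows by the Riemann–Hurwitz formula.

* (Halphen's bound [GP].) If an integral curve of degree $e$ and genus $g$ in $\mathbb P^3$ lies on no surface of degree less than $t$, and $t(t-1)<e$, then
$$2g-2\le e\,(e/t+t-4).\tag3$$

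## 1. Tangencies with a generic surface

In this section $X=\{F=0\}\subset\mathbb P^3$ is generic of degree $d\ge5$. We fix an integral surface $S$ of degree $k$ and sectional genus $\pi$ such that the scheme $X\cap S$ is an integral curve, of genus $g$. Our aim is to bound $\gamma(k,\pi)-g$.

Let $Y_0$ be the minimal resolution of the normalization of $S$, with canonical class $K_0$ and hyperplane class $H$. An integral curve is *exceptional* if it maps to a point of $\mathbb P^3$. The exceptional curves $E\subset Y_0$ have negative definite intersection matrix, and satisfy $K_0\cdot E\ge0$.

Since $X\cap S$ is reduced, $S$ is smooth and transverse to $X$ at a general point of it. So $X$ pulls back on $Y_0$ to $C_0+Z_0$, where $C_0$ is birational to $X\cap S$ and $Z_0$ is effective with exceptional components.

Blow up singular points of $C_0$ and of its successive strict transforms until the strict transform $C$ is smooth. Let $\varphi:Y\to\mathbb P^3$ be the resulting surface. Let $E_i$ be the total transforms of the curves introduced, and $m_i\ge2$ the multiplicities at the points blown up. Identifying divisors on $Y_0$ with their pullbacks, we have
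$$K_Y=K_0+\sum E_i,\qquad \varphi^*X=C+Z,\qquad Z=Z_0+\sum m_iE_i .$$
Since $H^2=k$ and $K_0\cdot H=2\pi-2-k$, adjunction gives
$$2\big(\gamma(k,\pi)-g\big)=-Z_0^2+K_0\cdot Z_0+\sum m_i(m_i-1)\ \ge0.\tag4$$
We shall control this quantity through the divisor
$$D=Z_0+\sum(m_i-1)E_i,\qquad\text{for which}\quad K_Y-Z=K_0-D .$$

We first describe how $S$ moves with $X$. Let $V$ be the space of forms of degree $d$. The coefficients of $F$ are algebraically independent, so there are derivations $\partial_G$ of the field $\mathbb C$, depending linearly on $G\in V$, such that applying $\partial_G$ to the coefficients of $F$ gives $G$.

On a Zariski open subset of $Y$ with étale coordinates $y_1,y_2$, the derivation $\partial_G$ extends uniquely to a derivation of $\mathcal O_Y$ killing $y_1$ and $y_2$. Write $\varphi$ in a standard affine chart and put
$$\varphi_j=\partial\varphi/\partial y_j,\qquad v_G=\partial_G\varphi .$$
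The transition functions of $\mathbb P^3$ are defined over $\mathbb Q$, so $v_G$ is a local section of $\varphi^*T_{\mathbb P^3}$. Changing $y_1,y_2$ changes $v_G$ by a combination of $\varphi_1$ and $\varphi_2$. Hence
$$s_G=\det(\varphi_1,\varphi_2,v_G)$$
is a global section of $K_Y+4H$, linear in $G$. Likewise a linear vector field $w\in\mathfrak{gl}_4$ gives a global section
$$t_w=\det(\varphi_1,\varphi_2,w\circ\varphi)$$
of $K_Y+4H$, and a form $w(F)\in V$.

**Lemma 1.1.** *For all linear forms $h,h'$, all forms $P$ of degree $d-1$, and all $w\in\mathfrak{gl}_4$, the sections*
$$h\,s_{h'P}-h'\,s_{hP}\in H^0(K_Y+5H),\qquad t_w+s_{w(F)}\in H^0(K_Y+4H)\tag5$$
*vanish on the divisor $Z$.*

*Proof.* Let $E$ be a component of $Z$, of multiplicity $z$. Near a general point of $E$ choose coordinates with $E=\{y_1=0\}$. Dehomogenize all forms, pull them back to $Y$, and write $f=F\circ\varphi$. Congruences below are modulo $y_1^z$.

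Suppose that $(G,v)$ and $(G',v')$ each consist of a form in $V$ and a local section of $\varphi^*T_{\mathbb P^3}$, with
$$dF(v)\equiv-G,\qquad dF(v')\equiv-G'.\tag6$$
Applying $dF$ to the linear relation among the four vectors $\varphi_1,\varphi_2,v,v'$ gives
$$-\frac{\partial f}{\partial y_1}\det(\varphi_2,v,v')+\frac{\partial f}{\partial y_2}\det(\varphi_1,v,v')-dF(v)\det(\varphi_1,\varphi_2,v')+dF(v')\det(\varphi_1,\varphi_2,v)=0 .$$
Now $y_1^z$ divides $\partial f/\partial y_2$, and $y_1^{z-1}$ divides $\partial f/\partial y_1$. Also $y_1$ divides $\varphi_2$, because $E$ is exceptional. So the first two terms are $\equiv0$, and
$$G\det(\varphi_1,\varphi_2,v')-G'\det(\varphi_1,\varphi_2,v)\equiv0.\tag7$$

By the chain rule, $G+dF(v_G)=\partial_Gf\equiv0$. Thus $(G,v_G)$ satisfies (6). So does the pair $(0,\ w\circ\varphi+v_{w(F)})$, because $dF(w)$ and $w(F)$ differ by a multiple of $F$.

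By (7), the sections $P\cdot(h\,s_{h'P}-h's_{hP})$ and $G\cdot(t_w+s_{w(F)})$ vanish to order at least $z$ along $E$. General $P$ and $G$ are nonzero at the point $\varphi(E)$ and may be cancelled. The assertion for every $P$ follows by linearity. $\square$

An *edge* is a non-exceptional integral curve in $Y$ along which $d\varphi$ has rank at most one. Equivalently, it is a non-exceptional integral curve on which every $t_w$ vanishes. The curve $C$ is not an edge.

**Lemma 1.2.** *If the integral curve $B\subset Y$ is neither exceptional nor an edge, then*
$$D\cdot B\le(K_0+5H)\cdot B .$$

*Proof.* By Lemma 1.1 it suffices to show that one of the sections (5) is not identically zero on $B$. Suppose they all are.

Consider products $G=h_1\cdots h_d$ of linear forms not vanishing identically on $B$. The ratio $s_G/G$ on $B$ is unchanged when one factor is replaced by another. It is therefore a rational section $\theta$ independent of $G$. These products span $V$, so on $B$ we have $s_G=\theta G$ for all $G\in V$. Consequently
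$$t_w=-\theta\,w(F)\quad\text{on }B,\text{ for all }w .$$

Since $B$ is not an edge, $\theta\ne0$. For the Euler field we have $t_w=0$ and $w(F)=d\cdot F$. So $F$ vanishes on $B$, that is, $B=C$. The displayed identity now says that $S$ and $X$ have the same tangent plane at a general point of $X\cap S$, a contradiction. $\square$

Edges need a different argument. Let $\Delta=\sum\alpha_EE$ be the $\mathbb Q$-divisor on $Y_0$, supported on exceptional curves, such that $K_0+\Delta$ is orthogonal to all of them. It is effective, by negative definiteness and the inequalities $K_0\cdot E\ge0$. Put
$$A=K_0+\Delta+4H,\qquad a=A\cdot H=3k+2\pi-2\ \ge k .$$

By the cone theorem, every $K_0$-negative extremal ray is spanned by a curve $R$ with $-3\le K_0\cdot R<0$. Such a curve is not exceptional, so $H\cdot R\ge1$. Hence $K_0+3H$ is nef. It follows that $K_0+4H$ and $A$ are nef.

**Lemma 1.3.** *If $B$ is an edge, then*
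$$D\cdot B\le2A\cdot B+\frac{2a}k\,H\cdot B .$$

*Proof.* Let $B_0$ be the image of $B$ in $Y_0$, let $\widetilde B$ be its normalization, and let $\Omega$ be the sum of the exceptional curves of $Y_0$. Since $B\ne C$, we have $\varphi(B)\not\subset X$.

For $b\in\widetilde B$ let $e_b$ be the order of $\varphi^*X$ at $b$. If $b$ lies on some $E_i$, then $D$ has order at most $e_b-1$ at $b$. If $b$ lies on $D$ but on no $E_i$, then it lies over $\Omega$, and the order of $D$ is at most $e_b$. Using (2) and then adjunction, we get
$$\begin{aligned}D\cdot B&\le\sum_{e_b>0}(e_b-1)+\Omega\cdot B_0\\&\le2g(\widetilde B)-2+6H\cdot B+\Omega\cdot B_0\\&\le K_0\cdot B_0+B_0^2+6H\cdot B+\Omega\cdot B_0 .\end{aligned}\tag8$$

Let $B^*=B_0+\sum\beta_EE$ be orthogonal to all exceptional curves of $Y_0$. Again $\beta_E\ge0$. Suppose that $E$ meets $B_0$, and put $c=-E^2$. From $B^*\cdot E=0$ we get $c\beta_E\ge1$. From $(K_0+\Delta)\cdot E=0$ we get $c\alpha_E\ge K_0\cdot E\ge c-2$. Thus $\alpha_E+2\beta_E\ge1$, and so
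$$\Omega\cdot B_0\le\Delta\cdot B_0+2(B^*-B_0)\cdot B_0=\Delta\cdot B_0+2(B^*)^2-2B_0^2 .$$
Adjunction also gives
$$-B_0^2\le K_0\cdot B_0+2\le(K_0+\Delta)\cdot B_0+2H\cdot B .$$
Substituting both inequalities into (8), we obtain
$$D\cdot B\le2A\cdot B+2(B^*)^2 .$$

The Hodge index theorem gives $(B^*)^2\le(H\cdot B)^2/k$. Finally $H\cdot B\le a$, because $B$ is a component of the zero divisor of a nonzero section $t_w$ of $K_Y+4H$. $\square$

**Proposition 1.4.** *We have*
$$0\le\gamma(k,\pi)-g\le18\,\frac{(3k+2\pi-2)^2}{k}.$$

*Proof.* Put $M=2A+\frac{2a}kH$. It is orthogonal to all exceptional curves of $Y$, and $M\cdot H=4a$. We claim that $M-D$ is nef.

On non-exceptional curves this follows from Lemmas 1.2 and 1.3, since $A$ is nef, $\Delta$ is effective and $a\ge k$. For an exceptional curve $E\subset Y$,
$$(M-D)\cdot E=C\cdot E+\Big(\sum E_i\Big)\cdot E .$$
The first term is nonnegative. So is the second, unless $E$ is a $(-1)$-curve contracted in $Y_0$. In that case the second term is $-1$ and the first is one of the $m_i$. This proves the claim.

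From $(M-D)^2\ge0$ and the Hodge index theorem,
$$-D^2\le M^2\le16a^2/k .$$
From $(K_0+4H)\cdot(M-D)\ge0$,
$$K_0\cdot D\le A\cdot M=2A^2+2a^2/k\le4a^2/k .$$
Now $-D^2=-Z_0^2+\sum(m_i-1)^2$ and $K_0\cdot D=K_0\cdot Z_0$, while $m_i(m_i-1)\le2(m_i-1)^2$. So (4) gives
$$2\big(\gamma(k,\pi)-g\big)\le-2D^2+K_0\cdot D\le36a^2/k.\qquad\square$$

## 2. Surfaces with many tangencies

We now show that for $k\le d$ the bound of Proposition 1.4 has the right order of magnitude. We start with a standard consequence of Bertini's theorem.

**Lemma 2.1.** *Let $S\subset\mathbb P^3$ be an integral surface of degree $k$ and sectional genus $\pi$. Let $p_1,\dots,p_\nu$ be smooth points of $S$ imposing independent conditions on forms of degree $t-1$, and let $m\ge2t+1$. Then a general form of degree $m$ whose restriction to $S$ vanishes doubly at the $p_i$ cuts out an integral curve with nodes at the $p_i$, of genus*
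$$k\binom m2+m(\pi-1)+1-\nu .$$

*Proof.* The ideal sheaf of the points is $t$-regular, hence generated by forms of degree $t$. Take a resolution of $S$ that is an isomorphism over the smooth locus, and blow up the $p_i$, with exceptional curves $E_i$.

The forms in question define a subsystem of $|mH-2\sum E_i|$. It contains all products $G_1G_2Q$, where $G_1,G_2$ have degree $t$ and vanish at the $p_i$, and $Q$ is arbitrary of degree $m-2t\ge1$. So it has no base points and defines a birational map.

Its general member is therefore smooth, irreducible and transverse to the $E_i$. The corresponding complete intersection in $\mathbb P^3$ is its birational image and is generically reduced, hence integral. Adjunction gives the genus. $\square$

**Lemma 2.2.** *For $k\ge1$ and $0\le\pi\le\binom{k-1}2$ there is a smooth irreducible locally closed subset $\Sigma\subset|\mathcal O_{\mathbb P^3}(k)|$, consisting of integral surfaces of sectional genus $\pi$, with*
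$$\dim\Sigma\ge2^{-10}(k+\pi)^2/k .$$

*Proof.* Write
$$\binom{k-1}2-\pi=\binom m2+j,\qquad m\ge1,\quad0\le j<m,$$
and put $b=k-m$. If $k\ge2$, then $b\ge1$ and $\pi\le\sum_{i=m}^{k-2}i\le(b-1)k$, so $k+\pi\le bk$.

Suppose first that $b<32$, so that $k+\pi\le32k$. By Severi's classical theorem, there is a family of integral plane curves of degree $k$ and genus $\pi$ of dimension $3k+\pi-1\ge k$. The cones over these curves with a fixed vertex give the required $\Sigma$.

Now let $b\ge32$. We use surfaces with one $m$-fold line and $j$ double lines. Let the $m$-fold line be $x_0=x_1=0$. If $j=0$, put $q=0$ and $J=(1)$. Otherwise write $j=4(q-1)+r$ with $1\le r\le4$. Choose general linear forms $h_1,\dots,h_q$ in $x_0,x_1$ and general linear forms $\lambda_1,\dots,\lambda_4$ in all four variables, and put
$$J=(h_1\cdots h_q,\ \ \lambda_1\cdots\lambda_4,\ \ h_1\cdots h_{q-1}\lambda_1\cdots\lambda_r).$$
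On a general plane $\Pi$, the first two generators cut out a reduced grid of $4q$ points, and the third selects $j$ of them. In either case $2q\le m$ and $2q\le m/2+1$.

Define three spaces of forms:

* $\Lambda$, the forms of degree $k$ in $(x_0,x_1)^m\cap J^2$;
* $R$, the forms of degree $q+4$ in $(x_0,x_1)^q\cap J$;
* $Q$, the forms of degree $k-2q-8$ in $(x_0,x_1)^{m-2q}$.

Then $R\cdot R\cdot Q\subset\Lambda$.

Blow up $\Pi$ at the point $x_0=x_1=0$ and at the $j$ points, with exceptional curves $E_0,E_1,\dots,E_j$. Each generator of $J$ has at most $q$ factors $h_i$ and at most four factors $\lambda_l$. Multiplying it by arbitrary forms in $x_0,x_1$, and by arbitrary forms in all variables, of the complementary degrees gives elements of $R$. Hence $R$ defines a base-point-free subsystem of $|(q+4)H-qE_0-\sum_{i\ge1}E_i|$.

The space $Q$ is spanned by products of forms of degree $m-2q$ in $x_0,x_1$ with arbitrary forms of degree $b-8\ge1$. It follows that $\Lambda$ defines a base-point-free birational subsystem of $|kH-mE_0-2\sum_{i\ge1}E_i|$. Its general member is smooth and irreducible, of genus
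$$\binom{k-1}2-\binom m2-j=\pi .$$
So a dense open subset $\Sigma\subset\mathbb P(\Lambda)$ consists of integral surfaces of sectional genus $\pi$.

Counting monomials by their degree $i$ in $x_2,x_3$, we find
$$\dim\Lambda\ge\dim Q=\sum_{i=0}^{b-8}(i+1)(k-2q-7-i).$$
For $i\le b/2-8$ the second factor is at least $k/2$. There are at least $b/4$ such $i$, so $\dim\Lambda\ge kb^2/64$. This suffices, because $(k+\pi)^2/k\le kb^2$. $\square$

**Proposition 2.3.** *Let $d\ge5$, $1\le k\le d$, $0\le\pi\le\binom{k-1}2$ and $0\le\nu\le2^{-10}(k+\pi)^2/k$. Then a generic surface $X$ of degree $d$ contains an integral curve in $|\mathcal O_X(k)|$ of genus $\gamma(k,\pi)-\nu$.*

*Proof.* Take $\Sigma$ as in Lemma 2.2, and put $t=\lfloor(d-1)/2\rfloor\ge k/4$. On any $S\in\Sigma$, the forms of degree $t-1$ span a space of dimension at least
$$\min(t,k)^3/6\ \ge\ k^3/384\ \ge\ \nu,$$
since $k+\pi\le k^2$. Also $\nu\le\dim\Sigma$.

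Let $I_0$ be the set of tuples $(S,p_1,\dots,p_\nu)$ in which $S\in\Sigma$ and the $p_i$ are smooth points of $S$ imposing independent conditions both on forms of degree $t-1$ and on $T_S\Sigma\subset H^0(\mathcal O_S(k))$. It is nonempty and irreducible.

The double points of $S$ at the $p_i$ impose independent conditions on forms of degree $d$. To see this, multiply the square of a form of degree $t-1$ that separates one point from the others by arbitrary forms. So the forms $F\in V$ whose restriction to $S$ vanishes doubly at the $p_i$ make up a vector bundle $I\to I_0$.

By Lemma 2.1 and constructibility, there is a dense open $I'\subset I$ on which $S\cap\{F=0\}$ is integral of genus $\gamma(k,\pi)-\nu$, with nodes at the $p_i$. Since $k\le d$, multiples of an equation $P$ of $S$ can be added to $F$. So we may also require $dF\ne0$ at each $p_i$.

It remains to show that $I'\to V$ is dominant. Fix a point of $I'$ and an affine chart containing the $p_i$. At $p_i$ we have $dF=\mu_i\,dP$ with $\mu_i\ne0$, and $p_i$ is a nondegenerate critical point of $F|_S$. Thus for $(S',F')$ near $(S,F)$, the function $F'|_{S'}$ has a unique critical point near $p_i$. Its critical value $c_i(S',F')$ is holomorphic in $(S',F')$.

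The derivative of $c_i$ in a direction $\dot P\in T_S\Sigma$ is $-\mu_i\dot P(p_i)$. By the definition of $I_0$, the map $(c_1,\dots,c_\nu)$ is therefore a submersion in the variable $S'$ alone. So for every $F'$ near $F$ there is $S'$ near $S$ with all $c_i(S',F')=0$. This gives a point of $I'$ over $F'$. $\square$

## 3. Conclusion

*Proof of Theorem 2.* An integral curve in $|\mathcal O_X(k)|$ is cut out by a surface of degree $k$, which must be integral. Part (i) follows from Proposition 1.4, because $3k+2\pi-2\le3(k+\pi)$. Part (ii) is Proposition 2.3. $\square$

*Proof of Corollary 3.* Since $\pi\le k^2/2$ and $36k+216\le d$,
$$18(3k+2\pi)^2/k\le162k+(216+36k)\pi\le162k+d\pi .$$
By the Noether–Lefschetz theorem and Proposition 1.4, every curve of degree $kd$ therefore has genus at least $\gamma(k,0)-162k$. The genus $\gamma(k,0)$ occurs by Theorem 2(ii), and $2\gamma(k,0)-2=(d-1)e-2d$. $\square$

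*Proof of Theorem 1.* Throughout, $d$ is large in terms of $n$. Put
$$l_k=\tfrac12kd(d-2n+1)+1,\qquad u_k=\gamma\Big(k,\binom{k-1}2\Big)=\tfrac12kd(d+k-4)+1 .$$

We first bound the last gap from above. A coordinate $\mathbb P^3$ meets $X$ in a generic surface $X'$, and we construct curves on $X'$.

Let $k\le d$ and $\pi_k=\lceil32\sqrt{kd}\,\rceil$. For $\pi\ge\pi_k$, Theorem 2(ii) allows every $\nu\le d$, and consecutive values of $\gamma(k,\pi)$ differ by $d$. Hence
$$\text{every integer in }[\gamma(k,\pi_k),\,u_k]\text{ is the genus of a curve of degree }kd.\tag9$$
(The interval may be empty.) We also have the identity
$$\gamma(k,\pi)-u_{k-1}=d\Big(\frac{d-1}2+\pi-\frac{(k-2)(k-3)}2\Big).\tag{10}$$

Let $k_1=\lceil\sqrt d+69d^{1/4}\rceil$ and $k_1\le k\le d$. Then $k^2-d\ge69kd^{1/4}$, while $2\pi_k\le64kd^{1/4}+2$. By (10), $\gamma(k,\pi_k)\le u_{k-1}$. So there is no gap in $[u_{k-1},u_k]$.

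For $k>d$, apply Lemma 2.1 to the surface $X'$, with general points and forms of degree $k$. With $t=\lfloor(k-1)/2\rfloor\ge k/4$, it gives every genus $u_k-\nu$ with $0\le\nu\le h^0(\mathcal O_{X'}(t-1))$. Moreover
$$h^0(\mathcal O_{X'}(t-1))\ge\sum_{0\le i\le d/8}\binom{t+1-i}2\ge\frac{dk^2}{1024}\ge\frac{3kd}2\ge u_k-u_{k-1}.$$
So again there is no gap in $[u_{k-1},u_k]$. Altogether,
$$L(n,d)<u_{k_1}\le\tfrac12d^{5/2}+35d^{9/4}.\tag{11}$$

Next we bound the last gap from below and count the gaps. Put
$$K=\big\lfloor(\sqrt d-2n-1)(d-\sqrt d-2n)/d\big\rfloor=\sqrt d-O(1).$$
By (1), a curve of degree greater than $Kd$ has genus greater than $l_K$. By (1) and the Lemma of the Appendix, a curve of degree at most $Kd$ has degree $kd$ for some $k\le K$, and genus in $[l_k,u_k]$.

These intervals are disjoint and not adjacent. Indeed, for $k\le K\le\sqrt d-2n-1$,
$$l_{k+1}-u_k=\tfrac d2\big(d-2n+1-k(k+2n-5)\big)\ge\tfrac d2 .$$
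In particular $l_K-1=\frac12d^{5/2}-O(d^2)$ is a gap. Together with (11), this proves the estimate for $L(n,d)$.

The interval $[l_k,u_k]$ contains $\frac12dk^2+O(kd)$ integers. By (9), at least $d\big(\binom{k-1}2-\pi_k\big)$ of them are genera. The number of genera below $l_K$ is therefore
$$\sum_{k<K}\Big(\tfrac12dk^2+O\big(kd+d\sqrt{kd}\big)\Big)=\tfrac16d^{5/2}+O(d^{9/4}).$$
By (11), only $O(d^{9/4})$ gaps are at least $l_K$. Hence
$$N(n,d)=\big(\tfrac12-\tfrac16\big)d^{5/2}+O(d^{9/4}).$$

Finally let $n=3$, and put
$$k=\Big\lfloor\sqrt d+\frac{d^{1/4}}{30}\Big\rfloor,\qquad p=\Big\lceil\frac{d^{3/4}}{15}\Big\rceil,\qquad g^*=\gamma(k,p)+1 .$$
We claim that $g^*$ is a gap. By the Noether–Lefschetz theorem, any integral curve on $X$ lies in some $|\mathcal O_X(k')|$. Let $g$ be its genus.

Suppose $k'<k$. Then $g\le u_{k-1}$. Since $\frac12(k^2-d)\le d^{3/4}/30+O(\sqrt d)$, identity (10) gives $u_{k-1}<g^*$.

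Suppose $k'>k$. Then (1) gives $g\ge\gamma(k,0)+\frac12d^2-O(d^{3/2})$, whereas $g^*=\gamma(k,0)+O(d^{7/4})$. So $g>g^*$.

Suppose $k'=k$, and write $g=\gamma(k,\pi)-\nu$ as in Theorem 2(i). If $\pi\le p$, then $g<g^*$. The function $\gamma(k,\pi)-162(k+\pi)^2/k$ increases with $\pi$ in the relevant range, since its derivative is at least $d-324k>0$. So if $\pi>p$,
$$g\ge\gamma(k,p)+d-162\,\frac{(k+p+1)^2}k=\gamma(k,p)+\Big(1-\frac{162}{225}+o(1)\Big)d>g^* .$$

Thus $g^*$ is a gap. As $g^*=\frac12d^{5/2}+\frac1{60}d^{9/4}+O(d^2)$, the proof is complete. $\square$

## Appendix

Here we supply a substitute for the Noether–Lefschetz theorem in higher dimension, in the range of degrees used above. Results of this kind for curves of small degree are due to Wu [W] and to Chen and Yang [CY].

**Lemma.** *Fix $n\ge3$, let $d$ be large, and put $\delta=d-\sqrt d-2n$. Let $C$ be an integral curve of genus $g$ and degree $e\le(\sqrt d-2n-1)\,\delta$ on a generic hypersurface $X\subset\mathbb P^n$ of degree $d$. Then $e=kd$ for an integer $k$, and $2g-2\le kd(d+k-4)$.*

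*Proof.* Let $s$ be the least degree of a surface containing a general projection of $C$ to $\mathbb P^3$. Put $t=\lfloor e/\delta\rfloor+1$. Then $t\le\sqrt d$ and $t(t-1)<e$. If $s\ge t$, then (1) and (3) give
$$d-2n+1\le e/t+t-4<\delta+\sqrt d-4=d-2n-4,$$
which is absurd. Hence
$$s\le e/\delta\le\sqrt d-2n-1 .$$
In particular $s^2<\delta$, so $s^3<e$.

We claim that an integral curve of degree $e>s^3$ in $\mathbb P^n$, whose general projection to $\mathbb P^3$ lies on a surface of degree $s$, lies on an integral surface of degree at most $s$. For $n=3$ this is clear. For $n>3$, project from a general point. By induction the curve lies on a cone $T$ which is an integral threefold of degree at most $s$.

Let $W$ be the common zero locus of the forms of degree $s$ vanishing on the curve. It is contained in the cone over the surface of degree $s$ attached to any general projection to $\mathbb P^3$. So $W$ contains no threefold, and every integral surface in $W$ has degree at most $s$.

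Cutting $T$ by one of these forms, we find an integral surface $S$ of degree at most $s^2$ containing the curve. If $S\not\subset W$, a second cut would give $e\le s^3$. So $S\subset W$, which proves the claim.

Now apply the claim to $C$, and let $k=\deg S\le s$. A curve of degree $e'$ and genus $g'$ has $2g'-2\le e'(e'-3)$. By (1), $X$ therefore contains no curve of degree less than $d-2n+4$. In particular $S\not\subset X$. The effective cycle $X\cdot S-C$ has degree
$$kd-e\le s(d-\delta)\le(\sqrt d-2n-1)(\sqrt d+2n)<d-2n,$$
so it is zero. Thus $e=kd$. Since $k\le s$, we may apply (3) with $t=k$, and this gives the bound on $g$. $\square$
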